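\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vfi}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\capq}{\operatorname{cap}_{p,q}}
\newcommand{\Capq}{\operatorname{Cap}_{p,q}}
\newcommand{\dive}{\operatorname{div}}

\begin{document}

\title[Admissible measures and removable sets]{Admissible measures and removable sets for nonlinear parabolic equations}
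\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p>1$ and $q>\max\{1,p-1\}$. We characterize the finite signed measures $\mu$ for which the Cauchy--Dirichlet problem for
\[
u_t-\Delta_pu+|u|^{q-1}u=\mu
\]
has a renormalized solution. They are the measures that do not charge the null sets of a capacity involving one time derivative in $L^{q/(q-1)}$ and $p$ space derivatives in $L^{q/(q-p+1)}$. The compact null sets of this capacity are exactly the removable sets for the equation. Its homogeneous version gives a condition that is necessary and, up to a multiplicative constant, sufficient for the global solvability of
\[
u_t-\Delta_pu=u^q+\mu .
\]
This extends the theorems of Baras and Pierre for the heat operator to the whole degenerate and singular range. The results hold for monotone operators with measurable coefficients.
\end{abstract}

\maketitle

{\bf Key words}: {\sl parabolic capacity, measure data, absorption and source terms, removable singularities, Wolff inequality.}

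\section{Introduction and main results}

Let $\Omega\subset\RR^N$ be a bounded domain, let $Q=(0,T)\times\Omega$, and let $\cM(Q)$ be the space of finite signed measures on $Q$. We want to know for which $\mu\in\cM(Q)$ one can solve
\begin{equation}\label{abs}
\begin{cases}
\cP u+|u|^{q-1}u=\mu&\text{in }Q,\\
u=0&\text{on }(\{0\}\times\Omega)\cup((0,T)\times\partial\Omega).
\end{cases}
\end{equation}
Here $\cP u=u_t-\dive a(t,x,\nabla u)$, where $a:\RR^{N+1}\times\RR^N\to\RR^N$ is a Carath\'eodory function such that, for some $\alpha,\beta>0$,
\begin{equation}\label{struct}
\begin{gathered}
a(t,x,\xi)\cdot\xi\ge\alpha|\xi|^p,\qquad |a(t,x,\xi)|\le\beta|\xi|^{p-1},\\
[a(t,x,\xi)-a(t,x,\xi')]\cdot(\xi-\xi')>0\quad\text{if }\xi\ne\xi'.
\end{gathered}
\end{equation}
The model is $\cP u=u_t-\Delta_pu$. Throughout the paper,
\[
p>1,\qquad q>\max\{1,p-1\},\qquad q_c=p-1+\frac pN .
\]

For the heat operator the answer is classical. Brezis and Friedman \cite{BF} discovered that Dirac masses are not admissible when $q\ge q_c$. Baras and Pierre \cite{BP1} then proved that $\mu$ is admissible if and only if it does not charge the sets of zero $W^{2,1}_{q'}$-capacity, and that these sets are the removable ones. In \cite{BP2} they treated the equation with a source term. Their proofs rest on linear duality.

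For $p\neq2$, every measure is admissible when $q<q_c$ (see \cite{BN1}), but only partial results are available when $q\ge q_c$. Petitta, Ponce and Porretta \cite{PPP} solved \eqref{abs}, with an arbitrary absorption term, for \emph{diffuse} measures, namely those vanishing on sets of zero parabolic $p$-capacity. Bidaut-V\'eron and Nguyen found two sufficient conditions that depend on $q$. In \cite{BN1}, $|\mu|$ is dominated by a product $F(t)\,dt\otimes\omega$, where $\omega$ satisfies the elliptic capacitary condition of \cite{BNV}. In \cite{BN2}, $p>2$ and $\mu$ satisfies the condition of Baras and Pierre for the heat operator. A nonexistence result for concentrated data is given in \cite{Pe}, and nonlinear operators with $p=2$ are studied in \cite{Ng}. The identification of the right capacity for $p\ne2$, and of necessary conditions for existence, is stated as an open problem in \cite[Section~2]{BN1}.

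\medskip
We show that the right capacity comes from a linear function space with two different exponents. Set
\[
D^p=(-\Delta_x)^{p/2},\qquad q'=\frac q{q-1},\qquad s=\frac q{q-p+1}.
\]
For $\vfi\in C_c^\infty(\RR^{N+1})$, let
\[
\cJ(\vfi)=\int_{\RR^{N+1}}|\vfi_t|^{q'}+|D^p\vfi|^s,\qquad
\|\vfi\|_X=\|\vfi\|_{L^s}+\|\vfi_t\|_{L^{q'}}+\|D^p\vfi\|_{L^s}.
\]
For a compact set $K\subset\RR^{N+1}$ we define
\[
\capq(K)=\inf\|\vfi\|_X,\qquad \Capq(K)=\inf\cJ(\vfi),
\]
where both infima are taken over all $\vfi\in C_c^\infty(\RR^{N+1})$ with $\vfi\ge\chi_K$. When $p=2$ we have $s=q'$, and $\|\cdot\|_X$ is a norm of $W^{2,1}_{q'}$. We denote by $\cM_{p,q}(Q)$ the set of $\mu\in\cM(Q)$ such that $\mu(K)=0$ for every compact $K\subset Q$ with $\capq(K)=0$.

Our first result is the following. The notion of solution, taken from \cite{PPP,PP}, is recalled in Definition~\ref{def}.

\begin{theorem}\label{thm1}
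Problem \eqref{abs} has a renormalized solution if and only if $\mu\in\cM_{p,q}(Q)$.
\end{theorem}

We can also describe what happens to an inadmissible datum. Every $\mu\in\cM(Q)$ splits uniquely as $\mu=\mu^*+\mu^\perp$, where $\mu^*\in\cM_{p,q}(Q)$ and $\mu^\perp$ is concentrated on a countable union of compact sets of zero capacity. The next theorem identifies $\mu^*$ as the reduced measure, in the terminology of \cite{BMP}.

\begin{theorem}\label{thm2}
Let $\mu\in\cM(Q)$, let $(\rho_n)$ be a sequence of mollifiers in $\RR^{N+1}$, and let $u_n$ solve \eqref{abs} with datum $\rho_n*\mu$. Then $(u_n)$ is relatively compact in $L^1(Q)$, and each of its limit points is a renormalized solution of \eqref{abs} with datum $\mu^*$.
\end{theorem}

By a \emph{weak solution} of
\begin{equation}\label{hom}
\cP u+|u|^{q-1}u=0
\end{equation}
in an open set we mean a locally bounded distributional solution with $\nabla u\in L^p_{\rm loc}$. A compact set $K\subset Q$ is \emph{removable} if every measurable function on $Q$ that is a weak solution in $Q\setminus K$ is a weak solution in $Q$. No sign or growth condition is imposed near $K$.

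\begin{theorem}\label{thm3}
A compact set $K\subset Q$ is removable if and only if $\capq(K)=0$.
\end{theorem}

Finally we consider the equation with a source term,
\begin{equation}\label{src}
\cP u=u^q+\mu\quad\text{in }\RR^{N+1},
\end{equation}
where $\mu$ is a nonnegative Radon measure. A \emph{solution} of \eqref{src} is a nonnegative distributional solution such that $u^q$ and $|\nabla u|^{p-1}$ are locally integrable and all truncations $\min\{u,k\}$ are supersolutions of $\cP v=0$ with gradient in $L^p_{\rm loc}$.

\begin{theorem}\label{thm4}
There exist $c_*,C_*>0$, depending only on $N,p,q,\alpha,\beta$, with the following properties.
\begin{itemize}
\item[(i)] If \eqref{src} has a solution $u$, then $\mu(K)+\int_Ku^q\le C_*\Capq(K)$ for every compact set $K$.
\item[(ii)] If $\mu(K)\le c_*\Capq(K)$ for every compact set $K$, then \eqref{src} has a solution. It can be chosen to vanish for $t<0$ if $\mu$ does.
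\end{itemize}
\end{theorem}

This is the parabolic counterpart of the theorem of Phuc and Verbitsky \cite{PV}. For $p\ne2$ and $q>q_c$, existence was obtained in \cite{BN1} for measures dominated by a time-independent one. When $q\le q_c$, no nonzero measure is dominated by a multiple of $\Capq$, so (i) also yields the critical Fujita exponent found in \cite{Ga} for the $p$-Laplacian. Measures on $\{t=0\}$ play the role of initial data. For them, the conditions above reduce to conditions on Bessel and Riesz capacities of order $p/(q-p+2)$; see Corollary~\ref{init}. We make no claim about uniqueness for measures that are not diffuse.

\medskip
The main difficulty is that $\cP$ has no fixed geometry. Where the solution has size $\la$, the natural cylinders of radius $r$ have length $\la^{2-p}r^p$ \cite{DiB}, whereas the capacity cannot depend on the solution. Our starting point is that a dyadic piece of a test function can be estimated by averages of $\vfi_t$ and $D^p\vfi$ over a cylinder of \emph{any} length. We can therefore run one stopping time argument, at each level $\la$, for the test function and for the measure or the solution together. This gives an inequality of Hedberg--Wolff type \cite{HW} (Propositions~\ref{wolff1} and~\ref{wolff2}). It also gives a bound on the flux $|\nabla u|^{p-1}$ without loss in the exponents (Proposition~\ref{flux}), which replaces the double integration by parts of the linear theory.

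We borrow several other ideas. Stopping times on intrinsic cylinders come from gradient regularity theory \cite{KL,AM}. The local energy estimate in Proposition~\ref{level} is one step of the Kilpel\"ainen--Mal\'y iteration \cite{KM}; see \cite{LSS} for a parabolic version. Proposition~\ref{MV} is a nonlinear analogue of an inequality of Maz'ya and Verbitsky \cite{MV}. The necessity part of Theorem~\ref{thm1} uses the existence theorem of \cite{PPP}, applied to the diffuse measures generated by the truncations of a solution.

\medskip
Section~2 contains the capacitary estimates, and Section~3 the estimates for sub- and supersolutions. Theorems~\ref{thm1} and~\ref{thm2} are proved in Section~4, Theorem~\ref{thm3} in Section~5, and Theorem~\ref{thm4} in Section~6. Section~7 deals with initial data.

\section{Capacitary estimates}

We write $z=(t,x)$ and $T_k(y)=\max\{-k,\min\{y,k\}\}$. Integrals with no domain are taken over $\RR^{N+1}$, and $\vfi$ is always in $C_c^\infty(\RR^{N+1})$. Unless otherwise stated, the constants $c,C>0$ depend only on $N,p,q,\alpha,\beta$. We fix $0<\delta<\min\{1,p-1,q-1\}$ so small that
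\[
\gamma:=q-\delta\ge(1+\delta)(p-1).
\]
Note that $\max\{1,q-1,q-p+1\}<\gamma<q$.

Let $\DD=\{2^j:j\in\mathbb Z\}$. Levels $\la$ always belong to $\DD$, and so do radii $r$ in sums. The cylinder of level $\la$ and radius $r$ is
\[
Q^\la_r(z)=(t-\la^{2-p}r^p,\,t+\la^{2-p}r^p)\times B_r(x),
\]
and we write $LQ^\la_r(z)=Q^\la_{Lr}(z)$. The \emph{critical radius} $r_\la$ is defined by $r_\la^{-p}=\la^{q-p+1}$.

For fixed $\la$ these cylinders are the balls of a metric. Let $R$ be a bounded function from a set $E$ into $\DD\cup\{0\}$. Choosing maximal disjoint families from the largest radius downwards, we find disjoint cylinders $Q_i=Q^\la_{R_i}(z_i)$, with $z_i\in E$ and $R_i=R(z_i)>0$, such that
\begin{equation}\label{vitali}
\text{each $z\in E$ with $R(z)>0$ lies in some $2Q_i$ with $R(z)\le R_i$.}
\end{equation}

For a nonnegative $\Lambda\in L^q(\RR^{N+1})$, let $R_\la[\Lambda](z)$ be the largest $r\in\DD$ such that
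\begin{equation}\label{large}
\fint_{Q^\la_r(z)}\Lambda^\gamma>\la^\gamma,
\end{equation}
or $0$ if there is none. This is a bounded function of $z$. Disjoint cylinders satisfying \eqref{large} have total volume at most $Cm_\la(\Lambda)$, where
\begin{equation}\label{mla}
m_\la(\Lambda)=\la^{-\gamma}\int_{\{\Lambda>\la/2\}}\Lambda^\gamma,
\qquad\text{and}\qquad
\sum_\la\la^qm_\la(\Lambda)\le C\int\Lambda^q .
\end{equation}

Let $Mf(z)$ be the supremum of the averages of $|f|$ over all sets $(t-\tau,t+\tau)\times B_R(x)$ with $\tau,R>0$. The operator $M$ is dominated by the composition of the maximal operators in $t$ and in $x$, so it is bounded on $L^b$ for $b>1$. Also, $M(k*f)\le k*Mf$ for every kernel $k\ge0$. The function $M\vfi$ is Lipschitz continuous, tends to zero at infinity, and dominates $|\vfi|$. Being a countable supremum of averages of $|\vfi|$, it satisfies $|\partial_tM\vfi|\le M\vfi_t$ and $|\nabla M\vfi|\le M|\nabla\vfi|$ almost everywhere. We set
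\begin{equation}\label{Lam}
\Lambda_\vfi=(MM\vfi_t)^{\frac1{q-1}}+(MMD^p\vfi)^{\frac1{q-p+1}},
\qquad\text{so that}\quad\int\Lambda_\vfi^q\le C\cJ(\vfi).
\end{equation}

Fix $\kappa\in C_c^\infty(B_1)$ with integral $1$ whose moments of order between $1$ and $p+N+2$ vanish, and let $\kappa_r=r^{-N}\kappa(\cdot/r)$. With convolution in $x$ only, define
\[
\vfi_r=(\kappa_r-\kappa_{2r})*\vfi,\qquad g_r=|\vfi_r|+r|\nabla\vfi_r|.
\]
Then $\vfi=\sum_r\vfi_r$ and $\nabla\vfi=\sum_r\nabla\vfi_r$.

\begin{lemma}\label{point}
Let $0<\eps\le1$, let $\Lambda\in L^q$ satisfy $\Lambda\ge\Lambda_{\vfi/\eps}$, and let $R_\la=R_\la[\Lambda]$. Then, for $r\in\DD$,
\begin{gather}
Mg_r(z)\le C\eps(r/r_\la)^p\quad\text{if }r>R_\la(z),\label{p1}\\
M\vfi\le C\sum_\la\la^{q-p+1}R_\la^p.\label{p2}
\end{gather}
Moreover, almost everywhere in $\{M\vfi\le1\}$,
\begin{gather}
|\partial_tM\vfi|\le\Lambda^{q-1},\qquad|\nabla M\vfi|^p\le C\Lambda^{q-p+1},\label{p3}\\
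|\nabla M\vfi|\le C\eps^{1/p}\sum_\la\la^{q-p+1}\min\{R_\la,r_\la\}^{p-1}.\label{p4}
\end{gather}
\end{lemma}

\begin{proof}
Taking Fourier transforms and using the vanishing moments, we can write $\kappa_1-\kappa_2=D^p\theta$ with $|\theta|+|\nabla\theta|\le C(1+|x|)^{-N-1}$. Hence, for every $y\in B_r(x)$,
\begin{equation}\label{gr}
g_r(t,x)\le Cr^pM(D^p\vfi)(t,y),\qquad|\partial_tg_r(t,x)|\le CM\vfi_t(t,y).
\end{equation}
For an arbitrary $\tau>0$ and $I=(t-\tau,t+\tau)$, it follows that
\[
g_r(t,x)\le\fint_Ig_r(\cdot,x)+\int_I|\partial_tg_r(\cdot,x)|
\le C\fint_{I\times B_r(x)}\big(r^pMD^p\vfi+\tau M\vfi_t\big).
\]
The right-hand side is a convolution. Applying $M$ and taking $\tau=\la^{2-p}r^p$, we get
\[
Mg_r(z)\le C\eps r^p\fint_{Q^\la_r(z)}\big(\Lambda^{q-p+1}+\la^{2-p}\Lambda^{q-1}\big).
\]
H\"older's inequality now gives \eqref{p1}.

Fix $z$ and $r$, and consider the set of levels with $R_\la(z)\ge r$. If it is empty, then $Mg_r(z)=0$, by \eqref{p1} with $\la\to0$. If it has a largest element $\la$, we apply \eqref{p1} at level $2\la$. In both cases,
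\begin{equation}\label{sum}
\begin{split}
Mg_r(z)&\le C\sum_{\la:\,R_\la(z)\ge r}\eps(r/r_\la)^p,\\
\min\{1,Mg_r(z)\}&\le C\sum_{\la:\,R_\la(z)\ge r}\min\{1,\eps(r/r_\la)^p\}.
\end{split}
\end{equation}
If the set is unbounded, both sums are infinite and \eqref{sum} still holds. Summing the first inequality over $r$ gives \eqref{p2}.

Since $g_r(t,x)\le C\fint_{B_{2r}(x)}|\vfi(t,\cdot)|$, we have $Mg_r\le CM\vfi$. Thus $Mg_r\le C$ on $\{M\vfi\le1\}$. We also have $|\nabla M\vfi|\le\sum_rr^{-1}Mg_r$. Then \eqref{p4} follows from the second inequality in \eqref{sum} and from
\[
\sum_{r\le R}\frac{\min\{1,\eps(r/r_\la)^p\}}r
\le C\min\Big\{\frac{\eps R^{p-1}}{r_\la^p},\frac{\eps^{1/p}}{r_\la}\Big\}
\le C\eps^{1/p}r_\la^{-p}\min\{R,r_\la\}^{p-1}.
\]
By \eqref{gr}, $Mg_r\le C\min\{1,r^p\Lambda^{q-p+1}\}$ on $\{M\vfi\le1\}$. Dividing by $r$ and summing gives the second bound in \eqref{p3}. The first one is immediate.
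\end{proof}

Let $\sigma$ be a finite nonnegative measure. We call a cylinder $Q^\la_r(z)$ with $r\in\DD$ \emph{heavy} if $\sigma(Q^\la_r(z))>\la r^N$. Let $O_\la(\sigma)$ be the union of the heavy cylinders of level $\la$, and define the energies
\[
\cE_\ell(\sigma)=\sum_{\la\ge\ell}\la^q|O_\la(\sigma)|\quad(\ell\ge0),\qquad\cE=\cE_0.
\]
The next two propositions show that $\cE$ is dual to $\cJ$.

\begin{proposition}\label{wolff1}
We have
\begin{align}
\int M\vfi\,d\sigma&\le C\big(\cE(\sigma)+\cJ(\vfi)\big),\label{w1}\\
\int|\vfi|\,d\sigma&\le C\big(\cE_1(\sigma)+\cJ(\vfi)\big)+C\|\sigma\|(1+\|\vfi\|_X).\label{w2}
\end{align}
\end{proposition}

\begin{proof}
Let $R_\la=R_\la[\Lambda_\vfi]$. For fixed $\la$, apply \eqref{vitali} to the largest radius for which $Q^\la_r(z)$ is heavy or satisfies \eqref{large} with $\Lambda=\Lambda_\vfi$. The cylinders $2Q_i$ are not heavy, so
\[
\int R_\la^p\,d\sigma\le\sum_iR_i^p\,\sigma(2Q_i)\le C\la^{p-1}\sum_i|Q_i|
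\le C\la^{p-1}\big(|O_\la(\sigma)|+m_\la(\Lambda_\vfi)\big).
\]
Now \eqref{w1} follows from \eqref{p2}, \eqref{mla} and \eqref{Lam}.

For \eqref{w2}, write $|\vfi|\le|\kappa_2*\vfi|+\sum_{r\le1}g_r$ and note that $|\kappa_2*\vfi|\le C\|\vfi\|_X$. The proof of \eqref{sum}, restricted to levels $\la\ge1$, gives
\[
\sum_{r\le1}g_r\le C+C\sum_{\la\ge1}\la^{q-p+1}R_\la^p,
\]
and we conclude as before.
\end{proof}

A \emph{packing} for $\sigma$ is a finite family of heavy cylinders $Q_i=Q^{\la_i}_{r_i}(z_i)$ in which cylinders of the same level are disjoint. Its \emph{size} is $S=\sum_i\la_i^q|Q_i|$. By Vitali's lemma, $\cE_\ell(\sigma)$ is comparable to the supremum of the sizes of packings with all levels at least $\ell$.

\begin{proposition}\label{wolff2}
For every packing of size $S$ there exists $\vfi\ge0$ such that
\[
\int\vfi\,d\sigma\ge cS,\qquad\cJ(\vfi)\le CS,\qquad\|\vfi\|_{L^s}\le C(\max_ir_i)^pS^{1/s}.
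\]
\end{proposition}

\begin{proof}
Let $\psi_i$ be rescaled copies of a fixed smooth function, with $\chi_{Q_i}\le\psi_i\le\chi_{2Q_i}$, and set
\[
\vfi=\sum_i\la_i^{q-p+1}r_i^p\psi_i.
\]
The first inequality holds because the $Q_i$ are heavy.

The function $D^p\psi_i$ vanishes outside the time interval of $2Q_i$ and is bounded by $Cr_i^{-p}(1+|x-x_i|/r_i)^{-N-p}$. Thus $r_i^p\int|D^p\psi_i|\,g\le C\int_{Q_i}Mg$ for every $g\ge0$. If $A_\la$ is the union of the cylinders of level $\la$ in the packing, we obtain
\[
\int|D^p\vfi|\,g\le C\int Mg\sum_\la\la^{q-p+1}\chi_{A_\la}.
\]
The last sum is comparable to its largest term, so its $s$-th power is at most $C\sum_\la\la^q\chi_{A_\la}$. By duality, $\int|D^p\vfi|^s\le CS$. The same argument applies to $|\vfi_t|\le C\sum_i\la_i^{q-1}\chi_{2Q_i}$ in $L^{q'}$, and to $\vfi$ in $L^s$.
\end{proof}

For a nonnegative Radon measure $\sigma$, let $[\sigma]\in[0,\infty]$ be the least constant such that $\sigma(K)\le[\sigma]\Capq(K)$ for all compact $K$. We write $\sigma_E$ for the restriction of $\sigma$ to $E$.

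\begin{corollary}\label{trace}
The following statements hold.
\begin{itemize}
\item[(i)] $[\sigma]<\infty$ if and only if there is $A$ such that $\cE(\sigma_E)\le A\sigma(E)$ for all compact $E$. If $[\sigma]\le1$, one can take $A=C$.
\item[(ii)] $\sigma(\{M\vfi\ge1\})\le C[\sigma]\cJ(\vfi)$.
\item[(iii)] If $q\le q_c$ and $[\sigma]<\infty$, then $\sigma=0$. If $q>q_c$, then $[g]<\infty$ for every nonnegative $g\in L^1\cap L^\infty$.
\end{itemize}
\end{corollary}

\begin{proof}
Suppose $[\sigma]<\infty$, and apply Proposition~\ref{wolff2} to a packing for $\sigma_E$. For $L\ge1$,
\[
cS\le\int_E\vfi\,d\sigma\le L\sigma(E)+[\sigma]\int_L^\infty\cJ(\vfi/y)\,dy
\le L\sigma(E)+C[\sigma]L^{1-\min\{q',s\}}S.
\]
Taking $L$ large gives $\cE(\sigma_E)\le A\sigma(E)$.

Conversely, assume this inequality and let $E=\{M\vfi\ge1\}$, which is compact. By \eqref{w1}, $L\sigma(E)\le CA\sigma(E)+C\cJ(L\vfi)$. With $L=CA+1$ we get $\sigma(E)\le C_A\cJ(\vfi)$. This completes (i). Normalizing $[\sigma]=1$, it also gives (ii).

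Let $q\le q_c$, so that $q_c>1$, and suppose that $\sigma(E)>0$ for a compact $E$. For small $\la$ there is a cylinder of radius comparable to $\la^{-1/N}$ and length comparable to $\la^{1-q_c}$ that contains $E$ and is heavy for $\sigma_E$. Its volume is comparable to $\la^{-q_c}$. Hence $\cE(\sigma_E)=\infty$ and $[\sigma]=\infty$.

Let $q>q_c$, and allow the constants to depend on $g$. A cylinder that is heavy for $g\chi_E$ satisfies $c\la^{p-1}\le r^p\le C\la^{-p/N}$, so $\la\le C$. Its volume is at most $C\la^{1-p}r^p\le C\la^{-q_c}$ times its mass. Therefore $\cE(g\chi_E)\le C\sum_{\la\le C}\la^{q-q_c}\int_Eg$, and (i) applies.
\end{proof}

We end this section with two duality statements. The first is in the spirit of Feyel and de La Pradelle \cite{FP}. We call a finite measure $\sigma\ge0$ \emph{$X$-bounded} if there is $L$ such that $\int\vfi\,d\sigma\le L\|\vfi\|_X$ for all $\vfi\ge0$.

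\begin{lemma}\label{dual}
{\rm(i)} If $\mu\in\cM_{p,q}(Q)$ and $\eps>0$, there exists $\mu'\in\cM(Q)$ such that $\|\mu-\mu'\|\le\eps$ and $|\mu'|$ is $X$-bounded.

{\rm(ii)} For a compact set $K$ the following are equivalent: $\capq(K)>0$; $K$ carries a nonzero $X$-bounded measure; $K$ carries a nonzero finite measure $\sigma\ge0$ with $\cE_1(\sigma)<\infty$.
\end{lemma}

\begin{proof}
(i) Let $\sigma=|\mu|$. By inner regularity, $\sigma\in\cM_{p,q}(Q)$. We claim that, for some $L$,
\[
\int T_1(\vfi)\,d\sigma\le\eps+L\|\vfi\|_X\quad\text{for all }\vfi\ge0.
\]
Otherwise there are $\vfi_j\ge0$ with $\|\vfi_j\|_X\le2^{-j}$ and $\int T_1(\vfi_j)\,d\sigma>\eps$. Then $\sum_j\vfi_j=\infty$ on a compact set $K\subset Q$ with $\sigma(K)>0$. The partial sums diverge uniformly on $K$ and are bounded in norm. Thus $\capq(K)=0$, a contradiction.

The expression $\int(1-\theta+\theta\vfi)\,d\sigma-L\|\vfi\|_X$ is concave in $\vfi\ge0$. It is affine and continuous in $\theta$ on the weak$^*$ compact set $\{0\le\theta\le1\}\subset L^\infty(\sigma)$, and by the claim its minimum in $\theta$ is at most $\eps$. The minimax theorem gives one $\theta$ for which it is at most $\eps$ for all $\vfi\ge0$. Taking $\vfi=0$, and then large multiples of any $\vfi\ge0$, we see that $\mu'=\theta\mu$ has the required properties.

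(ii) If $\capq(K)>0$, then $\min_K\vfi\le\|\vfi\|_X/\capq(K)$ for $\vfi\ge0$. The minimax theorem gives an $X$-bounded probability measure on $K$.

Let $\sigma$ be $X$-bounded. Heavy cylinders of level $\la\ge1$ satisfy $r^N\le\|\sigma\|$. For packings with such levels, Proposition~\ref{wolff2} gives $S\le C_\sigma(S^{1/q'}+S^{1/s})$. Hence $\cE_1(\sigma)<\infty$.

Finally, if $\cE_1(\sigma)<\infty$ and $\capq(K)=0$, then \eqref{w2} bounds $L\sigma(K)$ independently of $L>0$. So $\sigma(K)=0$.
\end{proof}

\section{Estimates for subsolutions and supersolutions}

We abbreviate $a(t,x,\nabla u)$ to $a(\nabla u)$. If the truncations of $u$ have gradients in $L^p_{\rm loc}$, then $\nabla u$ is defined by $\nabla u=\nabla T_k(u)$ on $\{|u|<k\}$. Since $-a(t,x,-\xi)$ also satisfies \eqref{struct}, every estimate for $u$ has a counterpart for $-u$. Our choices of test functions are justified by the following chain rule.

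\begin{lemma}\label{chain}
Suppose that $w_t-\dive F+g=\sigma$ in an open set, where $w\in L^\infty_{\rm loc}$, $\nabla w\in L^p_{\rm loc}$, $F\in L^{p'}_{\rm loc}$, $g\in L^1_{\rm loc}$ and $\sigma$ is a Radon measure. If $S\in C^2(\RR)$, then
\[
S(w)_t-\dive(S'(w)F)+S''(w)F\cdot\nabla w+S'(w)g=\theta\sigma
\]
for some Borel function $\theta$ with $\inf S'\le\theta\le\sup S'$.
\end{lemma}

\begin{proof}
Convolve the equation with $\rho_n$, multiply by $S'(\rho_n*w)$ and let $n\to\infty$. The function $\theta$ is a local weak$^*$ limit in $L^\infty(|\sigma|)$ of $\check\rho_n*S'(\rho_n*w)$, where $\check\rho_n(z)=\rho_n(-z)$.
\end{proof}

By approximation, we may thus test differential inequalities with $S'(w)\psi$, where $S'\ge0$ is Lipschitz and piecewise $C^1$, and $\psi\ge0$ is Lipschitz with compact support.

The next estimate is the key to Theorem~\ref{thm3} and to the necessary conditions in Theorems~\ref{thm1} and~\ref{thm4}. Set
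\[
m=\frac{pq}\delta,\qquad\zeta_\vfi=T_1\big((2M\vfi-1)^+\big).
\]
The function $\zeta_\vfi$ is Lipschitz and has compact support. It equals $1$ where $\vfi\ge1$ and vanishes where $M\vfi\le1/2$.

\begin{proposition}\label{flux}
Let $u\ge0$ be bounded, with $\nabla u\in L^p_{\rm loc}$ and $\cP u+u^q\ge0$ in $\RR^{N+1}$. If $\zeta=\zeta_\vfi$ or $\zeta=1-\zeta_\vfi$, then
\[
\int u\,|\partial_t\zeta^m|+\beta\int|\nabla u|^{p-1}|\nabla\zeta^m|\le\frac12\int u^q\zeta^m+C\cJ(\vfi).
\]
\end{proposition}

\begin{proof}
We may assume that $\int u^q\zeta^m<\infty$. Given $0<\eps\le1$, let
\[
\Lambda=u\zeta^{m/q}+\Lambda_{\vfi/\eps},\qquad R_\la=R_\la[\Lambda].
\]
Fix $\la$, let $(Q_i)$ be given by \eqref{vitali} for $R_\la$, and put $\varrho_i=\min\{R_i,r_\la\}$.

\smallskip\noindent
\emph{Step 1.} We prove that
\begin{equation}\label{cacc}
\int_{2Q_i}|\nabla u|^{p-1}\zeta^{m-1}\le C(\la/\varrho_i)^{p-1}|Q_i|.
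\end{equation}
Let $w=1+u/\la$. We have $m-p=m\gamma/q$, and $4Q_i$ does not satisfy \eqref{large}. Hence
\begin{equation}\label{weight}
w^b\zeta^{m-p}\le(1+\Lambda/\la)^b\quad\text{for }0\le b\le\gamma,
\qquad\fint_{4Q_i}(1+\Lambda/\la)^\gamma\le C.
\end{equation}
Take $\chi_{2Q_i}\le\psi\le\chi_{4Q_i}$ with $|\nabla\psi|\le C/R_i$ and $|\psi_t|\le C\la^{p-2}R_i^{-p}$. Testing with $w^{-\delta}(\psi\zeta)^m$ gives
\begin{multline*}
\frac{\alpha\delta}\la\int\frac{|\nabla u|^p}{w^{1+\delta}}(\psi\zeta)^m
\le\int\frac{u^q}{w^\delta}(\psi\zeta)^m+\beta\int\frac{|\nabla u|^{p-1}}{w^\delta}|\nabla(\psi\zeta)^m|\\
+\frac\la{1-\delta}\int w^{1-\delta}|\partial_t(\psi\zeta)^m|.
\end{multline*}
We apply Young's inequality to the second term on the right and use \eqref{p3}. The left-hand side is then at most
\[
C\int_{4Q_i}\zeta^{m-p}\Big[\la^qw^\gamma+\la^{p-1}w^{p-1-\delta}\big(R_i^{-p}+\Lambda^{q-p+1}\big)
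+\la w^{1-\delta}\big(\la^{p-2}R_i^{-p}+\Lambda^{q-1}\big)\Big].
\]
In each term the powers of $w$ and $\Lambda$ add up to at most $\gamma$. By \eqref{weight}, the integral is at most $C(\la^q+\la^{p-1}R_i^{-p})|Q_i|$. Since $\la^q=\la^{p-1}r_\la^{-p}$, we obtain
\[
\int_{2Q_i}\frac{|\nabla u|^p}{w^{1+\delta}}\zeta^m\le C(\la/\varrho_i)^p|Q_i|.
\]
By \eqref{weight} we also have $\int_{2Q_i}w^{(1+\delta)(p-1)}\zeta^{m-p}\le C|Q_i|$. H\"older's inequality gives \eqref{cacc}.

\smallskip\noindent
\emph{Step 2.} Summation over the levels.

By \eqref{vitali} and \eqref{cacc},
\[
\int|\nabla u|^{p-1}\zeta^{m-1}\min\{R_\la,r_\la\}^{p-1}\le C\la^{p-1}\sum_i|Q_i|\le C\la^{p-1}m_\la(\Lambda).
\]
The gradient of $\zeta$ vanishes where $M\vfi>1$. Thus \eqref{p4} and \eqref{mla} give
\[
\int|\nabla u|^{p-1}|\nabla\zeta^m|\le C\eps^{1/p}\int\Lambda^q\le C\eps^{1/p}\Big(\int u^q\zeta^m+\cJ(\vfi/\eps)\Big).
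\]
Choose $\eps$ so that $C\beta\eps^{1/p}\le1/4$. Finally, $m\ge q'$, so
\[
u|\partial_t\zeta^m|\le\tfrac14u^q\zeta^m+C(M\vfi_t)^{q'}.
\]
This completes the proof.
\end{proof}

The existence results rely on an estimate for the level sets of subsolutions. Let $u\in L^q\cap L^\infty(\RR^{N+1})$ and $f\in L^1(\RR^{N+1})$ be nonnegative, with $\nabla u\in L^p_{\rm loc}$ and
\[
\cP u\le f\quad\text{in }\RR^{N+1}.
\]
Given $0<\eta<1$, we call $Q^\la_r(z)$, $r\in\DD$, \emph{active} if
\[
\fint_{Q^\la_r(z)}(u/\la)^\gamma\chi_{\{u>\la\}}>\eta
\qquad\text{or}\qquad\int_{Q^\la_r(z)}f>\eta\la r^N.
\]

\begin{proposition}\label{level}
Let $\ell\ge0$, and let $E^*$ and $E_\la$, $\la\ge\ell$, be measurable sets. Assume that $E^*$ contains every active cylinder of level $\la\ge\ell$ centered in $E_\la$. Then
\[
\sum_{\la\ge\ell}\la^q|E_\la\cap\{u>2\la\}|
\le C\eta^{p/N}\int_{E^*\cap\{u>\ell\}}u^q+C\cE_\ell(f\chi_{E^*}/\eta).
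\]
\end{proposition}

\begin{proof}
\emph{Step 1.} If $Q^\la_{4r}(z)$ is not active, then
\begin{equation}\label{onestep}
|Q^\la_{2r}(z)\cap\{u>2\la\}|\le C\eta^{1+p/N}|Q^\la_r(z)|.
\end{equation}
The change of unknown $u\mapsto\la^{-1}u(\la^{2-p}r^pt,rx)$ preserves \eqref{struct}, so we may take $\la=r=1$. Let $\psi$ be a cut-off function for $Q^1_2(z)$ in $Q^1_4(z)$. We test, up to an arbitrary time, with $(1-u^{-\delta})^+\psi^p$. The primitive $\int_0^u(1-y^{-\delta})^+dy$ lies between $c\,T_1((u-1)^+)^2$ and $u\chi_{\{u>1\}}$. By Young's inequality,
\begin{multline*}
\operatorname*{ess\,sup}_t\int_{\RR^N}T_1((u-1)^+)^2\psi^p\,dx+\int_{\{u>1\}}\frac{|\nabla u|^p}{u^{1+\delta}}\psi^p\\
\le C\int_{Q^1_4(z)}\Big[\big(u+u^{(1+\delta)(p-1)}\big)\chi_{\{u>1\}}+f\Big]\le C\eta.
\end{multline*}
Now \eqref{onestep} follows by applying to $v=T_1((u-1)^+)\psi^p$ the inequality
\begin{equation}\label{GN}
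\int|v|^{p(N+2)/N}\le C\Big(\int|\nabla v|^p\Big)\Big(\operatorname*{ess\,sup}_t\int_{\RR^N}v^2\,dx\Big)^{p/N};
\end{equation}
see \cite[Chapter~I, Proposition~3.1]{DiB}.

\smallskip\noindent
\emph{Step 2.} Covering.

For $z\in E_\la$, let $R(z)$ be the largest radius of an active cylinder of level $\la$ centered at $z$, or $0$ if there is none. This function is bounded. By Lebesgue's differentiation theorem it is positive almost everywhere in $E_\la\cap\{u>2\la\}$. Using \eqref{vitali} and \eqref{onestep},
\begin{align*}
|E_\la\cap\{u>2\la\}|&\le C\eta^{1+p/N}\sum_i|Q_i|\\
&\le C\eta^{p/N}\la^{-\gamma}\int_{E^*\cap\{u>\la\}}u^\gamma+C|O_\la(f\chi_{E^*}/\eta)|.
\end{align*}
We multiply by $\la^q$ and sum, using $\gamma<q$.
\end{proof}

We shall pass to the limit by a local form of a standard compactness result; compare \cite{BDGO}.

\begin{lemma}\label{compact}
Let $(u_n)$ be functions on an open set whose truncations have gradients in $L^p_{\rm loc}$. Assume that $|u_n|^q+|\nabla u_n|^p(1+|u_n|)^{-1-\delta}$ is bounded in $L^1_{\rm loc}$ and that, for each $k$, the distributions $\cP T_k(u_n)$ are measures with locally uniformly bounded mass. Then, along a subsequence, $u_n\to u$ and $\nabla u_n\to\nabla u$ almost everywhere. Moreover, $\cP u_n\to\cP u$ and $\cP T_k(u_n)\to\cP T_k(u)$ in the sense of distributions.
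\end{lemma}

\begin{proof}
By the Aubin--Simon lemma, $(T_k(u_n))$ is relatively compact in $L^1_{\rm loc}$. This gives a subsequence converging almost everywhere. Let $w=T_k(u_n)-T_k(u_l)$ and $F=a(\nabla T_k(u_n))-a(\nabla T_k(u_l))$. Lemma~\ref{chain} with $S'$ approximating $T_\eps$ shows that the integral of $F\cdot\nabla w\,\chi_{\{|w|<\eps\}}$ over a compact set is $O(\eps)$, uniformly in $n,l$. Hence $F\cdot\nabla w\to0$ locally in measure as $n,l\to\infty$. By strict monotonicity the gradients converge locally in measure. Finally,
\begin{equation}\label{equi}
\int_E|\nabla u_n|^{p-1}\le\Big(\int_E\frac{|\nabla u_n|^p}{(1+|u_n|)^{1+\delta}}\Big)^{1/p'}\Big(\int_E(1+|u_n|)^\gamma\Big)^{1/p},
\end{equation}
so the fluxes are locally equi-integrable and Vitali's theorem applies.
\end{proof}

Let $f\ge0$ be bounded with compact support. We denote by $\cG f$ and $\cH f$ the solutions in $\RR^{N+1}$ of
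\[
\cP v=f\qquad\text{and}\qquad\cP v+v^q=f,
\]
respectively, obtained as increasing limits, as $R\to\infty$, of the solutions in $\RR\times B_R$ that vanish on the lateral boundary and for large negative times. They are nonnegative and bounded, have gradients in $L^p$, and are nondecreasing in $f$. They inherit the usual estimates
\begin{equation}\label{GH}
\begin{gathered}
\int(\cH f)^q\le\int f,\qquad\alpha\int|\nabla T_k(\cG f)|^p\le k\int f,\\
\operatorname*{ess\,sup}_t\|(\cG f-\cG\tilde f)(t)\|_{L^1(\RR^N)}\le\|f-\tilde f\|_{L^1}.
\end{gathered}
\end{equation}

\begin{corollary}\label{univ}
If $\vfi\ge1$ on $\{f>0\}$, then $\displaystyle\int_{\{M\vfi\le1/2\}}(\cH f)^q\le C\cJ(\vfi)$.
\end{corollary}

\begin{proof}
Let $v=\cH f$ and $\zeta=1-\zeta_\vfi$. Test the equation with $1-\zeta^m$, which has compact support and equals $1$ on $\{f>0\}$. Since $\int v^q\le\int f<\infty$, we get
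\[
\int v^q\zeta^m\le\int v\,|\partial_t\zeta^m|+\beta\int|\nabla v|^{p-1}|\nabla\zeta^m|.
\]
The conclusion follows from Proposition~\ref{flux}.
\end{proof}

Note that this bound does not depend on the size of $f$.

\section{Equations with absorption: proofs of Theorems~\ref{thm1} and~\ref{thm2}}

We write $h(u)=|u|^{q-1}u$.

\begin{definition}\label{def}
A function $u\in L^q(Q)$ is a renormalized solution of \eqref{abs} if $T_k(u)\in L^p(0,T;W^{1,p}_0(\Omega))$ for every $k>0$, $|\nabla u|^{p-1}\in L^1(Q)$, and there exist $\tau_k\in\cM(Q)$, converging narrowly to zero as $k\to\infty$, such that
\[
\int_Q\big[-T_k(u)\psi_t+a(\nabla T_k(u))\cdot\nabla\psi+h(u)\psi\big]=\int_Q\psi\,d(\mu+\tau_k)
\]
for every $\psi\in C_c^\infty([0,T)\times\Omega)$.
\end{definition}

This formulation was introduced in \cite{PPP} for diffuse measures, with $\|\tau_k\|\to0$. Narrow convergence was proposed in \cite{PP} for general nonnegative measures. Renormalized solutions are distributional solutions. We use two results from \cite{PPP}.
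\begin{itemize}
\item[(A)] If $w\in L^p(0,T;W^{1,p}_0(\Omega))\cap L^\infty(Q)$ and $\cP w\in\cM(Q)$, then $\cP w$ is diffuse \cite[Proposition~3.1]{PPP}.
\item[(B)] If $\mu$ is diffuse, a subsequence of the solutions of \eqref{abs} with data $\rho_n*\mu$ converges almost everywhere to a renormalized solution for which $\|\tau_k\|\to0$ \cite[Theorem~5.2 and its proof]{PPP}.
\end{itemize}
We also recall the standard estimates for the bounded energy solutions $v,\tilde v$ of \eqref{abs} with bounded data $f,\tilde f$ (see \cite[Sections~3--5]{PPP}):
\begin{equation}\label{std}
\begin{gathered}
\|h(v)-h(\tilde v)\|_{L^1(Q)}\le\|f-\tilde f\|_{L^1(Q)},\qquad\|v(t)\|_{L^1(\Omega)}\le\int_0^t\!\!\int_\Omega|f|,\\
\alpha\int_Q|\nabla T_k(v)|^p\le k\|f\|_{L^1(Q)},\qquad\|\cP T_k(v)\|_{\cM(Q)}\le\|f-h(v)\|_{L^1(Q)}.
\end{gathered}
\end{equation}
The third estimate bounds $\int_Q|\nabla v|^p(1+|v|)^{-1-\delta}$. Hence Lemma~\ref{compact} applies to the sequence $(u_n)$ of Theorem~\ref{thm2}.

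\begin{proposition}\label{suff}
If $\mu\in\cM_{p,q}(Q)$, then $(|u_n|^q)$ is equi-integrable.
\end{proposition}

\begin{proof}
By Lemma~\ref{dual}(i) and the first estimate in \eqref{std}, we may assume that $\sigma=|\mu|$ is $X$-bounded. Fix $0<\eta<1$.

\smallskip\noindent
\emph{Step 1.} We have $\sup_n\cE_\ell(\rho_n*\sigma/\eta)\to0$ as $\ell\to\infty$.

Otherwise there are packings for measures $\rho_{n_j}*\sigma/\eta$ whose sizes $S_j$ are bounded away from zero and whose lowest levels tend to infinity. Their radii tend to zero, since $\la r^N<\|\sigma\|/\eta$. Let $\vfi_j$ be given by Proposition~\ref{wolff2}, and set $\tilde\vfi_j=\check\rho_{n_j}*\vfi_j/S_j\ge0$. Then
\[
\int\tilde\vfi_j\,d\sigma\ge c\eta,\qquad\sup_j\|\tilde\vfi_j\|_X<\infty,\qquad\|\tilde\vfi_j\|_{L^s}\to0.
\]
Thus $(\tilde\vfi_j,\partial_t\tilde\vfi_j,D^p\tilde\vfi_j)$ tends weakly to zero in $L^s\times L^{q'}\times L^s$. By Mazur's lemma, some convex combinations of the $\tilde\vfi_j$ tend to zero in the norm $\|\cdot\|_X$. This contradicts the $X$-boundedness of $\sigma$.

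\smallskip\noindent
\emph{Step 2.} Conclusion.

Extend $u_n^+$ by zero outside $Q$. Testing with $\eps^{-1}T_\eps(u_n^+)\psi$, where $0\le\psi\in C_c^\infty(\RR^{N+1})$, and letting $\eps\to0$, we find that $\cP u_n^+\le\rho_n*\sigma$ in $\RR^{N+1}$. Proposition~\ref{level} with $E_\la=E^*=\RR^{N+1}$ gives
\[
\int_{\{u_n>4\ell\}}u_n^q\le C\eta^{p/N}\|\mu\|+C\cE_\ell(\rho_n*\sigma/\eta).
\]
Let $\ell\to\infty$ and then $\eta\to0$. The same argument applies to $u_n^-$.
\end{proof}

We prove the necessary condition in a class larger than that of renormalized solutions. By \eqref{std}, it contains all limits of solutions with data bounded in $L^1(Q)$.

\begin{proposition}\label{nec}
Let $u\in L^q(Q)$ satisfy $T_k(u)\in L^p(0,T;W^{1,p}_0(\Omega))$ for every $k$ and $|\nabla u|^{p-1}\in L^1(Q)$. If $\nu_k=\cP T_k(u)$, $k\in\mathbb N$, is a bounded sequence in $\cM(Q)$, then $\nu=\cP u$ belongs to $\cM_{p,q}(Q)$.
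\end{proposition}

\begin{proof}
We have $\nu_k\to\nu$ weakly$^*$ and, along a subsequence, $|\nu_k|\to\bar\nu$ weakly$^*$ for some finite measure $\bar\nu$. Let $K\subset Q$ be compact with $\capq(K)=0$, and fix $\psi\in C_c^\infty(Q)$ with $\chi_K\le\psi\le1$.

\smallskip\noindent
\emph{Step 1.} Solutions generated by the part of $\nu_k$ near $K$.

Choose open sets $U_j\subset Q$ decreasing to $K$ and functions $\vfi_j\ge\chi_{U_j}$ with $\|\vfi_j\|_X\to0$. Choose $\omega_j\in C_c^\infty(U_j)$ with $\chi_K\le\omega_j\le1$. If $k_j\to\infty$ fast enough, then
\begin{equation}\label{diag}
\int\psi\omega_j\,d\nu_{k_j}\to\nu(K),\qquad
\int\psi(1-\omega_j)\,d|\nu_{k_j}|\to\int_{Q\setminus K}\psi\,d\bar\nu.
\end{equation}
By (A), the measure $\omega_j\nu_{k_j}$ is diffuse. Let $v_j$ be the solution of \eqref{abs} with this datum given by (B). The mollified data are eventually supported in $U_j$. By comparison, Corollary~\ref{univ} and Fatou's lemma,
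\[
\int_{Q\cap\{M\vfi_j\le1/2\}}|v_j|^q\le C\cJ(\vfi_j)\to0.
\]
Since $M\vfi_j\to0$ in $L^s$, it follows that $v_j\to0$ in measure.

By \eqref{std}, $(v_j)$ is bounded in $L^q(Q)$, and $k^{-1}\int_Q|\nabla T_k(v_j)|^p$ is bounded uniformly in $j$ and $k>0$. Taking $k$ small shows that $\nabla v_j\to0$ in measure. Using \eqref{equi}, we conclude that $v_j\to0$ and $a(\nabla v_j)\to0$ in $L^1(Q)$. The equation for $v_j$ then gives
\begin{equation}\label{conc}
\nu(K)=\lim_j\int_Qh(v_j)\psi.
\end{equation}

\smallskip\noindent
\emph{Step 2.} The absorption terms $h(v_j)$ cannot concentrate.

Given $b>0$, let $S\in C^2(\RR)$ be even and convex, with $S=0$ on $[0,b]$ and $S'=1$ on $[b+1,\infty)$. Apply Lemma~\ref{chain} to $T_l(v_j)-T_{k_j}(u)$, with $g=h(v_j)$ and $\sigma=(\omega_j-1)\nu_{k_j}+\tau_l$. The term containing $S''$ is nonnegative, and $\|\tau_l\|\to0$ as $l\to\infty$. With $w_j=v_j-T_{k_j}(u)$ and $F_j=a(\nabla v_j)-a(\nabla T_{k_j}(u))$, we obtain
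\[
\int_QS'(w_j)h(v_j)\psi\le\int\psi(1-\omega_j)\,d|\nu_{k_j}|+\int_Q\big[S(w_j)\psi_t-S'(w_j)F_j\cdot\nabla\psi\big].
\]
Here $w_j\to-u$ and $F_j\to-a(\nabla u)$ in $L^1(Q)$. Moreover, $S'(w_j)h(v_j)=|v_j|^q$ where $|v_j|\ge|u|+b+1$, so
\[
\big||v_j|^q-S'(w_j)h(v_j)\big|\le2\min\{|v_j|,|u|+b+1\}^q.
\]
The right-hand side tends to zero in $L^1(Q)$ because $u\in L^q(Q)$. By \eqref{diag} and \eqref{conc},
\[
|\nu(K)|\le\int_{Q\setminus K}\psi\,d\bar\nu+\int_{\{|u|>b\}}\big(|u||\psi_t|+\beta|\nabla u|^{p-1}|\nabla\psi|\big).
\]
Letting $b\to\infty$ and then $\psi\to\chi_K$, we get $\nu(K)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
If $u$ is a renormalized solution, then $(\tau_k)_{k\in\mathbb N}$ is bounded, and Proposition~\ref{nec} gives $\mu-h(u)\in\cM_{p,q}(Q)$. Since $|K|\le\capq(K)^s$, we have $L^1(Q)\subset\cM_{p,q}(Q)$. Thus $\mu\in\cM_{p,q}(Q)$.

Conversely, let $\mu\in\cM_{p,q}(Q)$, and let $u$ be a limit point of $(u_n)$ as in Lemma~\ref{compact}. By Proposition~\ref{suff}, $h(u_n)\to h(u)$ in $L^1(Q)$. Hence $\cP u=\nu:=\mu-h(u)$, and
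\[
\|\rho_n*\mu-h(u_n)\|_{L^1(Q)}\le\|\rho_n*\nu\|_{L^1(Q)}+o(1)\le\|\nu\|+o(1).
\]
By \eqref{std}, $\|\cP T_k(u)\|\le\|\nu\|$ for every $k$. Since $\cP T_k(u)\to\nu$ in distributions, this bound makes the convergence narrow. Finally, \eqref{std} gives $\|u(t)\|_{L^1(\Omega)}\le|\mu|((0,t]\times\Omega)$ for almost every $t$. This tends to zero with $t$, so test functions need not vanish at $t=0$. Thus Definition~\ref{def} holds with $\tau_k=\cP T_k(u)-\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Compactness follows from Lemma~\ref{compact} and the bound in $L^q(Q)$. Let $u_n^*$ be the solution with datum $\rho_n*\mu^*$. Passing to a subsequence, we may assume that $u_n\to u$ and $u_n^*\to u^*$ as in Lemma~\ref{compact}, and that $h(u_n)-h(u)\to\tau$ weakly$^*$ in $\cM(Q)$. By the previous proof, $u^*$ is a renormalized solution with datum $\mu^*$, and $h(u_n^*)\to h(u^*)$ in $L^1(Q)$.

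We have $\cP u+h(u)=\mu-\tau$. By Proposition~\ref{nec}, $\tau-\mu^\perp\in\cM_{p,q}(Q)$, and therefore $\|\tau\|\ge\|\mu^\perp\|$. On the other hand, the Brezis--Lieb lemma in $L^1$ and \eqref{std} give
\[
\|\tau\|+\|h(u)-h(u^*)\|_{L^1(Q)}\le\liminf_n\|h(u_n)-h(u_n^*)\|_{L^1(Q)}\le\|\mu^\perp\|.
\]
Hence $u=u^*$.
\end{proof}

\section{Removable singularities: proof of Theorem~\ref{thm3}}

In Steps 1 and 2 we assume that $\capq(K)=0$ and that $u$ is a weak solution of \eqref{hom} in $Q\setminus K$. In particular, $|K|=0$.

\smallskip\noindent
\emph{Step 1.} The function $u$ is bounded near $K$.

Fix an open set $G$ with $K\subset G\Subset Q$, and a constant $b$ such that $|u|\le b$ near $\partial G$. Let $U\Subset G$ be an open neighborhood of $K$, and set
\[
v_L=\cH(L\chi_U),\qquad y_L=u-b-v_L.
\]
Choose $\psi\in C_c^\infty(U)$ with $0\le\psi\le1$ and $\psi=1$ near $K$. Let $A\subset U\setminus K$ be the support of $(\psi_t,\nabla\psi)$, and let $k$ be a bound for $|u|$ on $A$.

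The function $y_L^+$ vanishes near $\partial G$. By Lemma~\ref{chain} and monotonicity,
\[
(y_L^+)_t-\dive\big(\chi_{\{y_L>0\}}[a(\nabla u)-a(\nabla v_L)]\big)\le0\quad\text{in }G\setminus K.
\]
Testing with $e^{-t}(1-\psi)$ gives
\begin{equation}\label{comp}
\int_{G\setminus U}y_L^+\le C'\int_{A\cap\{v_L<k\}}\big(1+|\nabla u|^{p-1}+|\nabla v_L|^{p-1}\big),
\end{equation}
where $C'$ denotes constants independent of $L$. Next, test the equation for $v_L$ with $(k+1-v_L)^+\tilde\psi^p$, where $0\le\tilde\psi\in C_c^\infty(U)$ equals $1$ on $A$. For large $L$ this gives
\[
\big(L-(k+1)^q\big)|A\cap\{v_L<k\}|+\frac\alpha2\int_{A\cap\{v_L<k\}}|\nabla v_L|^p\le C'.
\]
By H\"older's inequality, the right-hand side of \eqref{comp} tends to zero as $L\to\infty$. Thus $u-b\le\sup_Lv_L$ almost everywhere in $G\setminus U$.

By Corollary~\ref{univ} and monotone convergence,
\[
\int_{G\cap\{M\vfi\le1/2\}}\big((u-b)^+\big)^q\le C\cJ(\vfi)\quad\text{whenever }\vfi\ge\chi_U.
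\]
The neighborhood $U$ is arbitrary. We may therefore take a sequence $\vfi_j\ge0$ with $\vfi_j\ge1$ near $K$ and $\|\vfi_j\|_X\to0$, and we obtain $u\le b$ in $G$. In the same way, $u\ge-b$.

\smallskip\noindent
\emph{Step 2.} The equation holds across $K$.

The functions $\zeta_j=1-\zeta_{\vfi_j}$ vanish near $K$ and tend to $1$ in measure. By \eqref{p3} and \eqref{Lam}, $\partial_t\zeta_j\to0$ in $L^{q'}$ and $\nabla\zeta_j\to0$ in $L^{ps}$. Let $0\le\psi\in C_c^\infty(Q)$. Testing with $u(\psi\zeta_j)^p$ shows that $\int|\nabla u|^p(\psi\zeta_j)^p$ is bounded. Hence $\nabla(u\zeta_j)$ is bounded in $L^p_{\rm loc}(Q)$, and $u$ has a distributional gradient in $L^p_{\rm loc}(Q)$. Testing with $\psi\zeta_j$ and letting $j\to\infty$ gives \eqref{hom} in $Q$.

\smallskip\noindent
\emph{Step 3.} Sets of positive capacity are not removable.

If $\capq(K)>0$, then by Lemma~\ref{dual}(ii) the set $K$ carries a nonzero $X$-bounded measure $\sigma$. Clearly $\sigma\in\cM_{p,q}(Q)$. Let $u$ be a limit of the solutions $u_n\ge0$ with data $\rho_n*\sigma$. By Theorem~\ref{thm2}, $\cP u+u^q=\sigma\ne0$ in $Q$.

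It remains to check that $u$ is a weak solution in $Q\setminus K$. Let $\psi\in C_c^\infty(Q\setminus K)$ with $0\le\psi\le1$, and let $b\ge1$. For large $n$, testing with $u_n^b\psi^l$ gives
\[
\int\big(u_n^{q+b}+u_n^{b-1}|\nabla u_n|^p\big)\psi^l\le C_{\psi,b,l}\int\big(u_n^{b+1}+u_n^{b+p-1}\big)\psi^{l-p}.
\]
Since $q>\max\{1,p-1\}$, Young's inequality with $l$ large shows that the left-hand side is bounded. So $(\nabla u_n)$ is bounded in $L^p_{\rm loc}(Q\setminus K)$, and $(u_n)$ is bounded in $L^b_{\rm loc}(Q\setminus K)$ for every finite $b$. Bounded nonnegative subsolutions of $\cP v=0$ satisfy a local $L^b$--$L^\infty$ estimate for $b$ large \cite[Chapter~V]{DiB}. Hence $u$ is locally bounded in $Q\setminus K$, and $K$ is not removable. \qed

\section{Equations with a source term: proof of Theorem~\ref{thm4}}

The existence proof rests on the following estimate.

\begin{proposition}\label{MV}
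Let $q>q_c$. There exist $c_0,C_0>0$ such that $[(\cG f)^q]\le C_0$ for every bounded, compactly supported $f\ge0$ with $[f]\le c_0$.
\end{proposition}

\begin{proof}
Let $v=\cG f$. By \eqref{GH} and \eqref{GN} applied to $T_k(v)$, we have $|\{v>k\}|\le C_fk^{-q_c}$ for all $k>0$. Since $v$ is bounded and $q>q_c$, it follows that $v\in L^q$. By Corollary~\ref{trace}(iii), $[v^q]<\infty$.

We shall choose $\eta,\eps\in(0,1)$ depending only on $N,p,q,\alpha,\beta$, and then $c_0\le\eta$. Set
\[
Z(v)=\sup_{\la,z}\fint_{Q^\la_{r_\la}(z)}\big((2v/\la-1)^+\big)^q,
\]
and note that the integrand dominates $(v/\la)^q\chi_{\{v>\la\}}$.

\smallskip\noindent
\emph{Step 1.} There exists $\theta=\theta(\eta,\eps)>0$ such that
\begin{equation}\label{small}
Z(v)+c_0\le\theta\quad\Longrightarrow\quad r<\eps r_\la\ \text{ for every active }Q^\la_r(z).
\end{equation}
Let $r\ge\eps r_\la$. The cylinder $Q^\la_r(z)$ is covered by translates of $Q^\la_{r_\la}(0)$ of total volume at most $C_\eps|Q^\la_r(z)|$. So the average in the definition of an active cylinder is at most $C_\eps Z(v)$. A rescaled cut-off function gives
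\begin{equation}\label{capcyl}
\Capq\big(\overline{Q^\la_r(z)}\big)\le C\la r^N\big[(r_\la/r)^{p(q'-1)}+(r_\la/r)^{p(s-1)}\big].
\end{equation}
So the integral of $f$ over $Q^\la_r(z)$ is at most $C_\eps c_0\la r^N$. This proves \eqref{small}.

\smallskip\noindent
\emph{Step 2.} If $\eta$ and $c_0$ are small, then $Z(v)+c_0\le\theta$.

Assume for the moment that this inequality holds. Given $\ell\in\DD$ and $z$, let $E=Q^\ell_{r_\ell}(z)$, and let $E^*$ be the closure of $2Q^{\ell/4}_{r_{\ell/4}}(z)$. The radius $r_\la$ and the half-length $\la^{1-q}$ of $Q^\la_{r_\la}$ both decrease with $\la$. By \eqref{small}, $E^*$ contains all active cylinders of level $\la\ge\ell/4$ centered in $E$. Proposition~\ref{level} and Corollary~\ref{trace}(i) give
\[
\int_{E\cap\{v>\ell/2\}}v^q\le C\eta^{p/N}\int_{E^*\cap\{v>\ell/4\}}v^q+\frac C\eta\int_{E^*}f
\le C\Big(\eta^{p/N}Z(v)+\frac{c_0}\eta\Big)\ell^q|E|.
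\]
In the last inequality we used \eqref{capcyl} and $\ell r_\ell^N=c\,\ell^q|E|$. Hence $Z(v)\le C\eta^{p/N}Z(v)+Cc_0/\eta$. For small $\eta$ this yields $Z(v)\le C_1c_0/\eta$. We choose $c_0$ so that $C_1c_0/\eta+c_0<\theta$.

The same implication holds for $v_\tau=\cG(\tau f)$, $0\le\tau\le1$. The map $\tau\mapsto v_\tau$ is continuous in $L^q$, by \eqref{GH} and because $v_\tau\le v$. Only levels $\la\le2\|v\|_\infty$ contribute to $Z(v_\tau)$. For these levels, $\la^q|Q^\la_{r_\la}|=c\la^{-N(q-q_c)/p}$ is bounded away from zero. Thus $Z(v_\tau)$ is continuous in $\tau$. It vanishes at $\tau=0$ and takes no value in $(C_1c_0/\eta,\theta-c_0]$. The claim follows.

\smallskip\noindent
\emph{Step 3.} The capacitary estimate.

Let $K$ be compact and $\vfi\ge\chi_K$. Set $\Lambda^*=(M(\Lambda_\vfi^\gamma))^{1/\gamma}$, so that $\int(\Lambda^*)^q\le C\cJ(\vfi)$, and let $E_\la=K\cap\{\Lambda^*\le\la\}$.

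Let $Q^\la_r(z)$ be active, with $z\in E_\la$. Then $R_\la[\Lambda_\vfi](z)=0$, and $r<\eps r_\la$ by Steps 1 and 2. Using \eqref{p1},
\begin{align*}
1\le\vfi(z)&\le|\kappa_r*\vfi(z)|+\sum_{r'<r}g_{r'}(z)\\
&\le C\fint_{Q^\la_r(z)}\big(\vfi+\la^{2-p}r^p|\vfi_t|\big)+C\eps^p
\le C\fint_{Q^\la_r(z)}\vfi+C\eps^p.
\end{align*}
Fix $\eps$ so that $C\eps^p\le1/2$. Then $M\vfi\ge c_1$ on $Q^\la_r(z)$, for some $c_1=c_1(N,p,q)>0$. We may therefore apply Proposition~\ref{level} with $\ell=0$ and the compact set $E^*=\{M\vfi\ge c_1\}$. Splitting $K$ according to whether $v\le4\Lambda^*$, and using Corollary~\ref{trace}(i) and (ii), we find
\begin{align*}
\int_Kv^q&\le C\int(\Lambda^*)^q+C\sum_\la\la^q|E_\la\cap\{v>2\la\}|\\
&\le C\cJ(\vfi)+C\eta^{p/N}\int_{E^*}v^q+\frac C\eta\int_{E^*}f
\le C\big(1+\eta^{p/N}[v^q]\big)\cJ(\vfi).
\end{align*}
Thus $[v^q]\le C+C\eta^{p/N}[v^q]$. Since $[v^q]$ is finite, the conclusion follows if $\eta$ is small.
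\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm4}]
(i) Let $\vfi\ge\chi_K$ and $\zeta=\zeta_\vfi$. Proposition~\ref{flux} applies to $T_k(u)$, and by monotone convergence its conclusion holds for $u$. Testing \eqref{src} with $\zeta^m$, we get
\[
\int u^q\zeta^m+\int\zeta^m\,d\mu\le\frac12\int u^q\zeta^m+C\cJ(\vfi).
\]
All terms are finite and $\zeta=1$ on $K$, so (i) follows.

(ii) If $q\le q_c$, then $\mu=0$ by Corollary~\ref{trace}(iii), and we take $u=0$. Let $q>q_c$ and $\eps_0=c_0/(2C_0)$. The change of variables $(t,x)\mapsto(\eps_0t,\eps_0^{1/p}x)$ preserves \eqref{struct}, multiplies the right-hand side of \eqref{src} by $\eps_0$, and changes $[\mu]$ by at most a constant factor. It is therefore enough to solve
\[
\cP u=\eps_0u^q+\mu\qquad\text{when }[\mu]\le c_0/2.
\]

Let $f_n=\chi_{\{|z|<n\}}\rho_n*\mu$. Since $\Capq$ is translation invariant, $[f_n]\le c_0/2$. For $k\in\mathbb N$, iterate the map
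\[
v\longmapsto\cG\big(f_n+\eps_0\chi_{\{|z|<k\}}T_k(v^q)\big),
\]
starting from $v=0$. The iterates increase, and by Proposition~\ref{MV} they all satisfy $[v^q]\le C_0$. By \eqref{GH} they converge to a fixed point $u_{n,k}$. It is nondecreasing in $k$ and satisfies $[u_{n,k}^q]\le C_0$.

The functions $u_{n,k}$ are supersolutions, bounded in $L^q_{\rm loc}$. Testing with $(1+u_{n,k})^{-\delta}\psi^p$, where $\psi$ is a cut-off function, gives the gradient bound required in Lemma~\ref{compact}. The distributions $\cP T_l(u_{n,k})$ are nonnegative, and hence have locally bounded mass. By Lemma~\ref{compact} and a diagonal argument, $u_{n,k}\to u_k$ for every $k$ along one subsequence $n\to\infty$, with
\[
\cP u_k=\mu+\eps_0\chi_{\{|z|<k\}}T_k(u_k^q),\qquad u_k\le u_{k+1},\qquad[u_k^q]\le C_0.
\]
The $u_k$ satisfy the same local bounds. By monotone convergence and Lemma~\ref{compact}, $u=\lim_ku_k$ is a solution. If $\mu$ vanishes for $t<0$, so does every $u_k$, and hence $u$.
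\end{proof}

\section{Extension to measure initial data}

Given $u_0\in\cM(\Omega)$, we say that $u$ solves \eqref{abs} with initial datum $u_0$ if its extension by zero is a renormalized solution in $(-1,T)\times\Omega$ with datum $\mu+\delta_0\otimes u_0$. Similarly, a solution of the Cauchy problem for \eqref{src} with initial datum $u_0\ge0$ is a solution with datum $\mu+\delta_0\otimes u_0$ that vanishes for $t<0$. Set
\[
\vartheta=q-p+2.
\]
We denote by $C_{p/\vartheta,\vartheta'}$ and $\dot C_{p/\vartheta,\vartheta'}$ the Bessel and Riesz capacities in $\RR^N$ of order $p/\vartheta$ and exponent $\vartheta'$.

\begin{corollary}\label{init}
{\rm(i)} Let $q\ge q_c$. Problem \eqref{abs} with initial datum $u_0$ is solvable if and only if $\mu\in\cM_{p,q}(Q)$ and $u_0$ does not charge the sets of zero $C_{p/\vartheta,\vartheta'}$-capacity.

{\rm(ii)} Let $q>q_c$, and let $u_0\ge0$ be a Radon measure on $\RR^N$. The Cauchy problem for $\cP u=u^q$ with initial datum $\eps u_0$ has a global solution for some $\eps>0$ if and only if there is $A$ such that $u_0(E)\le A\,\dot C_{p/\vartheta,\vartheta'}(E)$ for all compact $E\subset\RR^N$.
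\end{corollary}

\begin{proof}
Let $\omega\ge0$ be a finite measure on $\RR^N$. The set $O_\la(\delta_0\otimes\omega)$ is contained in the union over $r\in\DD$ of the sets
\[
\{|t|<2\la^{2-p}r^p\}\times\{x:\omega(B_{2r}(x))>\la r^N\}.
\]
It contains the pairwise disjoint sets
\[
\{\la^{2-p}(r/2)^p\le|t|<\la^{2-p}r^p\}\times\{x:\omega(B_r(x))>\la r^N\}.
\]
Summing over $\la$, we find that $\cE(\delta_0\otimes\omega)$ is comparable to
\begin{equation}\label{slice}
\sum_rr^p\int_{\RR^N}\Big(\frac{\omega(B_r(x))}{r^N}\Big)^\vartheta dx.
\end{equation}
Likewise, $\cE_1(\delta_0\otimes\omega)$ is finite if and only if the part of \eqref{slice} with $r\le1$ is finite. Indeed, the region where $\omega(B_r(x))\le r^N$ contributes at most $C\|\omega\|$ to that part.

By Wolff's inequality \cite[Sections~3.6 and~4.5]{AH}, \eqref{slice} is comparable to $\|I_{p/\vartheta}*\omega\|_{L^\vartheta}^\vartheta$, and its part with $r\le1$ is comparable to $\|G_{p/\vartheta}*\omega\|_{L^\vartheta}^\vartheta$. Here $I$ and $G$ are the Riesz and Bessel kernels.

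A compact set $E$ has positive Bessel capacity exactly when it carries a nonzero $\omega$ with $G_{p/\vartheta}*\omega\in L^\vartheta$ \cite[Chapter~2]{AH}. By Lemma~\ref{dual}(ii),
\[
\capq(\{0\}\times E)=0\quad\Longleftrightarrow\quad C_{p/\vartheta,\vartheta'}(E)=0.
\]
Now (i) follows from Theorem~\ref{thm1}, since the solution constructed in its proof vanishes for $t<0$ when the datum does.

The capacitary condition in (ii) is equivalent to the bound $\|I_{p/\vartheta}*(u_0)_E\|_{L^\vartheta}^\vartheta\le A'u_0(E)$ for all compact $E$ \cite[Theorem~7.2.1]{AH}. By Corollary~\ref{trace}(i), this is equivalent to $[\delta_0\otimes u_0]<\infty$. Thus (ii) follows from Theorem~\ref{thm4}.
\end{proof}

For $p=2$ we have $\vartheta=q$, and we recover the capacities $C_{2/q,q'}$ and $\dot C_{2/q,q'}$ of the semilinear theory \cite{BP1,BP2}.

\end{document}
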